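\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\oh}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\con}{\mathbin{\lrcorner}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\at}{at}
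\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Transferring Lagrangian coverings]{Transferring Lagrangian coverings between isogenous hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a transfer theorem for Lagrangian subvarieties along twisted derived equivalences of hyperk\"ahler manifolds. An immersed Lagrangian submanifold carrying a suitable twisted local system produces a Lagrangian subvariety of the Fourier--Mukai partner. If it has maximal Albanese dimension, it produces a Lagrangian covering family. For manifolds of $K3^{[n]}$-type, this gives criteria for passing from one locally complete family to another in O'Grady's covering conjecture, by multiplying or dividing the degree by a square. The proof quantizes the Lagrangian submanifold and shows that its transform lives on a formal gerbe which admits only modules with isotropic support.
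\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A projective K3 surface is covered by curves, and each of them is Lagrangian. O'Grady conjectured that, in the same way, every projective hyperk\"ahler manifold admits a Lagrangian covering family. By specialization, the essential case is that of Picard number one.

In that case, covering families have been constructed one polarization type at a time, from an explicit model of the general manifold. Examples include
\begin{enumerate}
\item Fano varieties of lines on cubic fourfolds \cite{Voi92},
\item LLSvS eightfolds and double EPW sextics (cf.~\cite[Appendix A]{FGLZ}), and
\item double EPW cubes, which are covered by the images of Hilbert schemes of twisted cubics on Gushel--Mukai (GM) threefolds \cite{FGLZ}.
\end{enumerate}
Deformation theory does not connect different polarization types, since a Lagrangian subvariety stays over the Hodge locus of its class.

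Different polarization types can, however, be related by twisted derived equivalences. In this paper, we show that such equivalences transport Lagrangian coverings. We consider equivalences whose kernel $\cP$ on $Y\times X$ is a twisted vector bundle satisfying two conditions on its Chern classes. We call these kernels \emph{balanced} (Definition \ref{def-balanced}). The kernels constructed by Markman \cite{Mar} are of this kind. A balanced kernel determines a class $w_Y\in H^2(Y,\CC^*)$.

\begin{theorem}[Theorem \ref{thm-transfer}]\label{intro-transfer}
Let $X$ and $Y$ be projective hyperk\"ahler manifolds with a balanced kernel on $Y\times X$, and let $f\colon L\to Y$ be a Lagrangian immersion. Assume that $L$ carries a non-zero local system twisted by $f^*w_Y\cdot w_2(L)$.
\begin{enumerate}
\item The manifold $X$ contains a Lagrangian subvariety.
\item If $L$ has maximal Albanese dimension, then $X$ admits a Lagrangian covering family.
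\end{enumerate}
\end{theorem}

There is no restriction on the dimension, the deformation type or the Picard number, and no projective model of $X$ is needed.

\subsection*{Changing the degree}

For manifolds of $K3^{[n]}$-type, Theorem \ref{intro-transfer} links locally complete families whose degrees differ by a square factor. Write the Beauville--Bogomolov lattice as $\Lambda=\Lambda_{K3}\oplus\ZZ\delta$ with $\delta^2=2-2n$. The class of $\delta$ modulo $2$ does not depend on the marking.

\begin{theorem}[Theorem \ref{thm-degree}]\label{intro-degree}
Let $n\geq2$ and $d,m\geq1$. Let $\cM$ be a component of the moduli space of polarized manifolds of $K3^{[n]}$-type of degree $2d$, of any divisibility. Let $\cM'$ be the moduli space of degree $2dm^2$ and divisibility one.
\begin{enumerate}
\item Suppose that a very general $(Y,h)\in\cM$ admits a Lagrangian immersion $f\colon L\to Y$ such that $f^*h$ and $c_1(L)$ are pulled back from $H^2(\Alb(L),\QQ)$. Then every member of $\cM'$ admits a Lagrangian covering family.
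\item Suppose that a very general member $Y$ of $\cM'$ admits a Lagrangian immersion $f\colon L\to Y$ with $c_1(L)\equiv f^*\delta\pmod2$. Then every member of $\cM$ contains a Lagrangian subvariety. If $L$ has maximal Albanese dimension, then every member of $\cM$ admits a Lagrangian covering family.
\end{enumerate}
\end{theorem}

Thus one construction as in (1) settles O'Grady's conjecture for infinitely many locally complete families. As an illustration, we check the hypothesis for the Lagrangian threefolds of \cite{FGLZ}. It follows that a manifold of $K3^{[3]}$-type admits a Lagrangian covering family as soon as it has a line bundle whose degree is a non-zero perfect square (Theorem \ref{thm-sixfold}).

We do not prove O'Grady's conjecture in general. Our theorems need a Lagrangian immersion as input, and the condition on the local system is a real restriction (Remark \ref{rmk-limit}).

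\subsection*{Quantizations and gerbes}

The kernel $\cP$ has full support, so nothing in its definition makes the transform of a sheaf on $L$ have small support. We obtain this from a formal deformation.

The twisted local system allows a vector bundle on $L$ to be lifted to a quantization of $Y$. We lift $\cP$ as well. This forces a deformation of $X$ which is commutative to all orders, and which to first order is the gerbe of class $\bar\sigma_X$ (Proposition \ref{prop-kernel}). By semiregularity, a flat module on such a deformation has support of dimension at most $n=\frac12\dim X$, and the components of dimension $n$ are Lagrangian. On the other hand, the transform is a complex of length $n$, so the new intersection theorem bounds the dimension of its support from below by $n$. Finally, we vary the local system to move the support through any given point of $X$.

\subsection*{Related work}

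Voisin related Lagrangian coverings to the Lefschetz standard conjecture in \cite{Voi21}. In \cite{Voi18}, she constructed surface decompositions, which yield Lagrangian coverings, for most of the explicitly known families. Coisotropic subvarieties of moduli spaces of twisted sheaves on K3 surfaces are studied in \cite{CLZZ}.

The idea that a Fourier--Mukai transform exchanges non-commutative and gerby deformations goes back to Toda \cite{Tod} at first order and to Ben-Bassat, Block and Pantev \cite{BBP} for complex tori. Passing to the generic fibre of a formal deformation in order to constrain objects is the method of \cite{HMS}. First-order deformations of Lagrangian sheaves are central to the theory of atomic sheaves \cite{Bec,MarMod}.

Our main inputs are the equivalences of \cite{Mar,KK,MSYZ} and the quantization of Lagrangian submanifolds in \cite{DS}. A twisted form of the latter is also used in \cite{MDT}, to prove the vanishing of components of Mukai vectors.

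\subsection*{Plan of the paper}

In Section \ref{sec-prelim}, we collect the facts we need about Lagrangian families, Fourier--Mukai kernels and deformation quantization. In Section \ref{sec-kernel}, we quantize balanced kernels. In Section \ref{sec-transfer}, we prove Theorem \ref{intro-transfer}. In Section \ref{sec-degree}, we prove Theorem \ref{intro-degree} and apply it to double EPW cubes.

\subsection*{Notation and conventions}\leavevmode
\begin{itemize}
\item We work over $\CC$ in the analytic topology. Hyperk\"ahler manifolds have dimension $2n\geq4$, and $\sigma_X$ is the symplectic form of $X$. We write $\bar\sigma_X$ both for a class in $H^2(X,\CC)$ and for its image in $H^2(\oh_X)$.
\item A \emph{Lagrangian immersion} is an unramified morphism $f\colon L\to Y$ from a connected projective manifold of dimension $n$ with $f^*\sigma_Y=0$. We set $w_2(L):=\exp(\pi i\,c_1(L))\in H^2(L,\CC^*)$.
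\item A manifold $L$ has \emph{maximal Albanese dimension} if $\alb\colon L\to\Alb(L)$ is generically finite onto its image.
\item The \emph{degree} of a class is its Beauville--Bogomolov square.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

In this section, we fix our definitions and state the results from the literature that we use.

\subsection{Lagrangian covering families}

Following \cite{FGLZ}, a \emph{Lagrangian covering family} of $X$ consists of a flat projective morphism $p\colon\mathcal L\to B$ of quasi-projective manifolds and a dominant morphism $q\colon\mathcal L\to X$ which maps a general fibre of $p$ generically finitely onto a Lagrangian subvariety.

\begin{lemma}\label{lem-isotropic}
Let $Z$ be an effective cycle of pure dimension $k$ on a hyperk\"ahler manifold $X$. Then $\bar\sigma_X\cup[Z]=0$ if and only if every component of $Z$ is isotropic.
\end{lemma}

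\begin{proof}
We may assume $k\geq2$. If the components are isotropic, the class vanishes by the projection formula on a resolution. Conversely, let $\omega$ be a K\"ahler form. The form $\sigma_X\wedge\bar\sigma_X\wedge\omega^{k-2}$ is non-negative on the smooth part of each component, and vanishes exactly where the restriction of $\sigma_X$ does. If $\bar\sigma_X\cup[Z]=0$, its integral over $Z$ is zero.
\end{proof}

\begin{lemma}\label{lem-special}\leavevmode
\begin{enumerate}
\item If every point of a projective hyperk\"ahler manifold $X$ lies on a Lagrangian subvariety, then $X$ admits a Lagrangian covering family.
\item Let $\mathcal Y\to\Delta$ be a family of hyperk\"ahler manifolds over a ball. If a very general fibre contains a Lagrangian subvariety, then so does every fibre. The same holds for the property that every point lies on a Lagrangian subvariety.
\end{enumerate}
\end{lemma}

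\begin{proof}
(1): The Chow variety has countably many components. Hence one of them contains an irreducible Lagrangian subvariety and has members covering $X$. All its members are Lagrangian by Lemma \ref{lem-isotropic}. Now resolve the universal cycle and shrink the base.

(2): Fix an integral class $c$ of middle degree. The space of effective cycles of class $c$ in the fibres is proper over $\Delta$, since their volumes are locally bounded over $\Delta$ (cf.~\cite{Fuj}). By Lemma \ref{lem-isotropic}, the Lagrangian ones are those lying over the analytic subset $\{t\mid\sigma_t\cup c=0\}$. So their union $W_c\subset\mathcal Y$ and its image in $\Delta$ are closed analytic subsets. There are countably many classes $c$. By Baire's theorem, some $W_c$ surjects onto $\Delta$ in the first case and equals $\mathcal Y$ in the second.
\end{proof}

\subsection{Twisted local systems}

Let $w\in H^2(L,\CC^*)$ be represented by a locally constant cocycle $w_{ijk}$. A \emph{$w$-twisted local system} is given by locally constant invertible matrices with $g_{ij}g_{jk}g_{ki}=w_{ijk}$. We say $w$ is \emph{realizable} if there is one of positive rank. By taking duals, $w$ is realizable if and only if $w^{-1}$ is.

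\begin{lemma}\label{lem-heisenberg}
If $b\in\alb^*H^2(\Alb(L),\QQ)$, then $\exp(2\pi i\,b)$ is realizable.
\end{lemma}

\begin{proof}
We may replace $L$ by $\Alb(L)$, which is a classifying space for a lattice $\Gamma$. The class is then induced by a central extension $\widetilde\Gamma$ of $\Gamma$ by $\mu_N$ for some $N$. We need a finite-dimensional representation of $\widetilde\Gamma$ on which $\mu_N$ acts tautologically. The preimage of $N\Gamma$ is abelian and of finite index. Extend the tautological character to this subgroup and induce.
\end{proof}

\subsection{Fourier--Mukai kernels}

Let $X$ and $Y$ be projective hyperk\"ahler manifolds and $\cP$ a twisted vector bundle on $Y\times X$. We always normalize its transition matrices to have determinant one. Then its twisting cocycle is locally constant. By the K\"unneth formula, the class of this cocycle is the product of classes
\[w_Y\in H^2(Y,\CC^*),\qquad w_X\in H^2(X,\CC^*).\]
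The Atiyah class $\at\in H^1(\cE nd(\cP)\otimes\Omega^1_{Y\times X})$ is defined and has trace zero. Up to a non-zero constant, $\tr(\at^k)$ is the component $\kappa_k(\cP)\in H^{2k}(Y\times X,\QQ)$ of the normalized Chern character $\kappa(\cP)$.

\begin{definition}\label{def-balanced}
We say $\cP$ is a \emph{balanced kernel} if
\begin{enumerate}
\item it induces an equivalence between twisted derived categories of $Y$ and $X$,
\item $\kappa_3(\cP)=0$, and
\item the component of $\kappa_2(\cP)$ in $H^{2,0}(Y)\otimes H^{0,2}(X)$ is non-zero.
\end{enumerate}
\end{definition}

Fix a connected component of the moduli space of marked manifolds of $K3^{[n]}$-type. All marked manifolds below are taken in this component. We denote by $\rho_u$ the reflection of $\Lambda_\QQ$ in a vector $u$.

\begin{theorem}[{\cite{Mar,KK,MSYZ}}]\label{thm-markman}
Let $u\in\Lambda$ have divisibility one and $u^2=2r\geq4$. Let $Y$ and $X$ be marked projective manifolds of $K3^{[n]}$-type of Picard number one whose periods are exchanged by $\rho_u$. Then there is a balanced kernel on $Y\times X$ with
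\[w_Y=\exp\bigl(2\pi i\,(ju/r+\delta/2)\bigr)\quad\text{for some }j\in\ZZ.\]
\end{theorem}

Let us explain how to read this from the references. The isometry $-\rho_u$ is of $r$-cyclic type in the sense of \cite{Mar}. It preserves the K\"ahler cones, which here are the positive cones. Markman constructs a twisted bundle $\cP$ of rank $n!\,r^n$ such that $\kappa(\cP)\sqrt{\td}$ induces a degree reversing isomorphism on cohomology. This class therefore lies in $\bigoplus_kH^{2k}(Y)\otimes H^{2k}(X)$, and its term with $k=1$ is non-degenerate. This gives conditions (2) and (3). Condition (1) is \cite[Theorem 2.3]{KK}.

For the formula for $w_Y$, recall that $\cP$ is a deformation of a bundle on $S^{[n]}\times M^{[n]}$, where $M$ is a moduli space of bundles with isotropic Mukai vector $(r,H,s)$ on a K3 surface $S$. Its normalized first Chern class on $S^{[n]}$ is $H/r-\delta/2$ by \cite[(7.11)]{Mar}; see also \cite[Sections 1.4 and 2.3]{MSYZ}. The classes in $H^2(S,\ZZ)$ which stay integral under the associated isometry are those orthogonal to $H$ modulo $r$ (cf.~\cite{Bus}). So $H$ is congruent to a multiple of $u$ modulo $r$.

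\subsection{Deformation quantization}

We use the language of \cite{KS}. A \emph{DQ-algebroid} $\cA$ on a complex manifold $M$ is locally the sheaf $\oh_M[[\hbar]]$ with a star product. These sheaves are glued up to a $2$-cocycle of inner automorphisms. The star product may be commutative, and $\cA$ can be twisted by any locally constant cocycle with values in $\CC[[\hbar]]^*$. The local sheaves of rings are coherent and have Noetherian stalks. We write $\gr$ for the derived reduction modulo $\hbar$.

By \cite[Theorem 3.2.1]{KS}, the convolution of two coherent kernels is a bounded complex with coherent cohomology, provided that the middle manifold is compact. Convolution commutes with $\gr$. We will also use the following observation.

\begin{lemma}\label{lem-torsion}
Let $\cG$ be a bounded complex with coherent cohomology sheaves, all killed by a power of $\hbar$. Then $\gr\cG$ has class zero in the Grothendieck group of (twisted) coherent sheaves.
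\end{lemma}

\begin{proof}
By additivity, we may assume that $\cG$ is a module killed by $\hbar$. Then $\gr\cG$ has two cohomology sheaves, both equal to $\cG$, in adjacent degrees.
\end{proof}

\begin{theorem}[{\cite{PS,DS}}]\label{thm-DS}
A complex symplectic manifold $Y$ has a canonical DQ-algebroid $\cW$, compatible with local symplectomorphisms, with the following properties.
\begin{enumerate}
\item Modulo $\hbar^2$, and up to a twist by a class in $H^2(\oh_Y)$, it is the sheaf $\oh_Y\oplus\hbar\oh_Y$ with the product $ab+\frac\hbar2\{a,b\}$.
\item Along every Lagrangian submanifold $L$, there is a $w_2(L)$-twisted coherent $\cW$-module $\cS$ without $\hbar$-torsion such that $\cS/\hbar\cS$ is a twisted line bundle on $L$.
\end{enumerate}
\end{theorem}

Here (1) expresses the fact that the gluing isomorphisms commute with transposition, and so are even in $\hbar$ when written in Weyl symbols. Part (2) also applies to a Lagrangian immersion $f\colon L\to Y$. Indeed, $f$ extends to a local diffeomorphism from a neighbourhood of the zero section of its normal bundle, and we can pull back the complex symplectic structure.

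\section{Quantization of balanced kernels}\label{sec-kernel}

In this section, we fix a balanced kernel $\cP$ on $Y\times X$ and lift it to a quantization of $Y$. We start by describing the obstruction space.

\begin{lemma}\label{lem-mu}
The map
\begin{align*}
\mu\colon H^1(T_X)\oplus H^2(\oh_X)\oplus H^2(\oh_Y)&\longrightarrow H^2(Y\times X,\cE nd(\cP)),\\
(\theta,\beta,\beta')&\longmapsto\theta\con\at+(\beta+\beta')\cdot\mathrm{id}
\end{align*}
is an isomorphism. Moreover, if $\pi$ is the Poisson bivector of $Y$, then
\[\pi\con\at^2=\mu(0,\beta,\beta')\quad\text{with }\beta\neq0.\]
\end{lemma}

\begin{proof}
Let $o=\mu(\theta,\beta,\beta')$. Since $\tr(\at)=0$, we have
\begin{equation}\label{eq-trace}
\tr(o)=\mathrm{rk}(\cP)(\beta+\beta'),\qquad\tr(o\cdot\at)=\tfrac12\,\theta\con\tr(\at^2).
\end{equation}
The class $\kappa_2(\cP)$ is real. So by Definition \ref{def-balanced}(3), it contains $\bar\sigma_Y\otimes\sigma_X$ with a non-zero coefficient. Therefore, the component of $\tr(o\cdot\at)$ in $H^{0,2}(Y)\otimes H^{1,1}(X)$ is a non-zero multiple of $\bar\sigma_Y\otimes(\theta\con\sigma_X)$. Thus
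\begin{equation}\label{eq-theta}
\tr(o\cdot\at)=0\quad\Longrightarrow\quad\theta=0.
\end{equation}
Together with \eqref{eq-trace}, this shows that $\mu$ is injective.

Applying the equivalence on one factor identifies $\Ext^2(\cP,\cP)$ with $\Ext^2(\oh_\Delta,\oh_\Delta)$, computed in a twisted derived category of $X\times X$. By the local-to-global spectral sequence, its dimension is at most
\[h^2(\oh_X)+h^1(T_X)+h^0(\wedge^2T_X)=h^1(T_X)+2.\]
Hence $\mu$ is an isomorphism.

Now take $o=\pi\con\at^2$. By the cyclicity of the trace and Definition \ref{def-balanced}(2),
\[3\tr(o\cdot\at)=\pi\con\tr(\at^3)=0,\]
so $\theta=0$ by \eqref{eq-theta}. The component of $\tr(o)=\pi\con\tr(\at^2)$ in $H^2(\oh_X)$ is non-zero by Definition \ref{def-balanced}(3), so $\beta\neq0$.
\end{proof}

Given $c\in\hbar\CC[[\hbar]]$, let $\cA_Y$ be the algebroid $\cW$ twisted by $w_Y^{-1}\exp(c\,\bar\sigma_Y)$. Given a formal deformation $\cX$ of $X$ over $\CC[[\hbar]]$ and a class $\gamma\in H^2(X,1+\hbar\oh_\cX)$, let $\cA_X$ be $\oh_\cX$ twisted by $w_X\gamma$. Both are DQ-algebroids, and $\cA_X$ is locally the commutative ring $\oh_X[[\hbar]]$.

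\begin{proposition}\label{prop-kernel}
There exist $c$, $\cX$ and $\gamma$ such that
\begin{enumerate}
\item $\cP$ lifts to a locally free module $\widehat\cP$ over $\cA_X\boxtimes\cA_Y^{\mathrm{op}}$, and
\item modulo $\hbar^2$, the deformation $\cX$ is trivial and $\gamma=1+b\hbar\,\bar\sigma_X$ with $b\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work with \v Cech data on a product of sufficiently fine Stein covers and proceed order by order. Assume that $c$, $\cX$, $\gamma$ and $\widehat\cP$ have been constructed modulo $\hbar^k$.

We can lift $\cX$ modulo $\hbar^{k+1}$ because deformations of $X$ are unobstructed. We can lift $\gamma$ because $H^3(\oh_X)=0$, and we lift $c$ arbitrarily. Lift also the transition matrices of $\widehat\cP$. Their failure to satisfy the twisted cocycle condition is $\hbar^k$ times a $2$-cocycle with values in $\cE nd(\cP)$. The matrices can be corrected if and only if its class $o_k$ vanishes.

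Now change the gluing of $\cX$ by $\hbar^k\theta$ and the two twists by $\hbar^k\beta$ and $\hbar^k\beta'$. Up to the signs of the three arguments, this changes $o_k$ by $\mu(\theta,\beta,\beta')$. Since $\mu$ is surjective by Lemma \ref{lem-mu}, we can arrange that $o_k=0$. This proves (1).

For $k=1$, start from the trivial lifts. By Theorem \ref{thm-DS}(1), the product of two transition matrices is $g_{ij}g_{jk}+\frac\hbar2\{g_{ij},g_{jk}\}$. So $o_1$ is a non-zero multiple of $\pi\con\at^2$ plus a scalar class from $H^2(\oh_Y)$ (cf.~\cite{Tod}). By Lemma \ref{lem-mu}, the required correction has $\theta=0$ and $\beta\neq0$, which proves (2).
\end{proof}

\section{Lagrangian subvarieties from gerbes}\label{sec-transfer}

In this section, we prove Theorem \ref{intro-transfer}. We keep $\cA_X$, $\cA_Y$ and $\widehat\cP$ as in Proposition \ref{prop-kernel}. We will need ramified base changes $\hbar=s^e$ with $e\geq1$, and we denote the resulting DQ-algebroids over $\CC[[s]]$ by $\cA_X^{(e)}$ and $\cA_Y^{(e)}$.

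\subsection{Supports}

First, we show that the gerbe bounds supports from above.

\begin{proposition}\label{prop-support}
Let $\cH$ be a coherent $\cA_X^{(e)}$-module without $s$-torsion. Then $\Supp(\cH/s\cH)$ has dimension at most $n$, and its components of dimension $n$ are Lagrangian.
\end{proposition}

\begin{proof}
We have $\hbar^2\equiv0$ modulo $s^{e+1}$. So by Proposition \ref{prop-kernel}(2), $\cH/s^{e+1}\cH$ is a flat sheaf on the trivial deformation of $X$ over $\CC[s]/(s^{e+1})$, twisted by $w_X(1+bs^e\bar\sigma_X)$. Tensor it with the bundle $\cP^\vee|_{\{y\}\times X}$ for some $y\in Y$. This removes $w_X$ and does not change the support. Denote the result by $\widetilde F$, and set $F:=\widetilde F/s\widetilde F$.

The sheaf $\widetilde F/s^e\widetilde F$ is an ordinary flat deformation of the coherent sheaf $F$. Let $o\in\Ext^2(F,F)$ be the obstruction to extending it, without twist, over $\CC[s]/(s^{e+1})$. Twisting the gluing by $1+bs^e\bar\sigma_X$ changes this obstruction by $\pm b\,\bar\sigma_X\cdot\mathrm{id}_F$. Since the twisted extension $\widetilde F$ exists, we get
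\[o=\mp b\,\bar\sigma_X\cdot\mathrm{id}_F.\]

On a projective manifold, the semiregularity map $\tr(\exp(-\at_F)\cdot-)$ annihilates the obstructions to deforming a coherent sheaf. This is proved in \cite{BF} for curvilinear extensions such as ours, and in \cite{BLM} in general. As $b\neq0$, we obtain
\[\bar\sigma_X\cup\ch(F)=0.\]
The lowest term of $\ch(F)$ is a positive combination of the classes of the top-dimensional components of $\Supp F$. By Lemma \ref{lem-isotropic}, these components are isotropic, and the result follows.
\end{proof}

Next, we bound supports from below.

\begin{proposition}\label{prop-purity}
Let $\cV$ be a coherent $\cA_Y^{(e)}$-module without $s$-torsion whose support has dimension $n$, and let $\cG:=\widehat\cP\circ\cV$ be its convolution with $\widehat\cP$. Let $x\in X$ be a point at which the stalk of some cohomology sheaf of $\cG$ is not $s$-torsion. Then $x$ lies on a Lagrangian subvariety of $X$.
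\end{proposition}

\begin{proof}
Trivialize $\cA_X^{(e)}$ near $x$. Its completed local ring is $A=\CC[[x_1,\dots,x_{2n},s]]$. As $\cG$ is bounded with coherent cohomology, its completed stalk is represented by a minimal complex $K$ of finite free $A$-modules. We have
\[K\otimes_A\CC\cong R\Gamma\bigl(Y,\cP|_{Y\times\{x\}}\otimes\cV/s\cV\bigr).\]
This is the cohomology of a coherent sheaf with $n$-dimensional support. So $K$ is concentrated in degrees $0,\dots,n$.

By assumption, the support of $K$ has a minimal prime $\mathfrak p$ with $s\notin\mathfrak p$. The complex $K_\mathfrak p$ is not exact and has cohomology of finite length. By the new intersection theorem \cite{Rob}, the length of such a complex is at least $\dim A_\mathfrak p$. Hence $\mathfrak p$ has height at most $n$.

Choose $i$ with $H^i(K)_\mathf{p}\neq0$, and let $\cH$ be the quotient of the $i$-th cohomology sheaf of $\cG$ by its $s$-torsion. The completed stalk of $\cH$ at $x$ has $\mathfrak p$ in its support, so it has dimension at least $n+1$. Therefore, $\Supp(\cH/s\cH)$ has a component of dimension at least $n$ through $x$. This component is Lagrangian by Proposition \ref{prop-support}.
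\end{proof}

\subsection{Varying the local system}

Let $f\colon L\to Y$ be a Lagrangian immersion such that $f^*w_Y\cdot w_2(L)$ is realizable. Choose a non-zero local system $V$ twisted by the inverse class. Since $f^*\bar\sigma_Y=0$ in $H^2(L,\CC)$, the twist $\exp(c\,\bar\sigma_Y)$ is trivial on $L$, and we fix a trivialization. With $\cS$ as in Theorem \ref{thm-DS}(2), we obtain a coherent $\cA_Y$-module
\[\cV:=f_*(\cS\otimes_\CC V)\]
without $\hbar$-torsion and with support $f(L)$.

Let $\TT$ be the identity component of $\mathrm{Hom}(\pi_1(L),\CC^*)$. A point $\xi\in\TT(\CC[[s]])$ is a local system of free $\CC[[s]]$-modules of rank one on $L$. After a base change $\hbar=s^e$, we can tensor $\cS\otimes V$ with $\xi$. This gives an $\cA_Y^{(e)}$-module $\cV_\xi$ with the same properties as $\cV$.

\begin{proposition}\label{prop-move}
Assume that $L$ has maximal Albanese dimension, and let $x\in X$. Then there exist $e$ and $\xi$ such that the stalk at $x$ of some cohomology sheaf of $\widehat\cP\circ\cV_\xi$ is not $s$-torsion.
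\end{proposition}

\begin{proof}
Trivialize $\cA_X$ near $x$ and choose coordinates $x_1,\dots,x_{2n}$ centred at $x$. Setting them to zero in $\widehat\cP$ gives a locally free right $\cA_Y$-module $\widehat\cP_x$. Using the universal local system on $L\times\TT$, we also get a coherent module $\cV_\TT$ over $\cA_Y\boxtimes\oh_\TT[[\hbar]]$. The convolution
\[\cN:=\widehat\cP_x\circ\cV_\TT\]
is a bounded complex of $\oh_\TT[[\hbar]]$-modules with coherent cohomology. Let $\TT_1\subset\TT$ be the compact torus of unitary characters.

\medskip
\textbf{Step I}. \emph{The topological Chern character of $\gr\cN$ is non-zero on $\TT_1$.}

Consider the untwisted vector bundle $E:=f^*(\cP|_{Y\times\{x\}})\otimes(\cS/\hbar\cS)\otimes V$ on $L$. Then $\gr\cN$ is the pull-back, under the natural submersion $\TT\to\Pic^0(L)$, of the transform of $E$ by the Poincar\'e bundle. The map $\TT_1\to\Pic^0(L)$ is a diffeomorphism.

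By Grothendieck--Riemann--Roch, the Chern character of this transform is the image of
\[\alb_*\bigl(\ch(E)\td(L)\bigr)\]
under the Fourier isomorphism $H^*(\Alb(L),\QQ)\cong H^*(\Pic^0(L),\QQ)$. The leading term of the displayed class is $\mathrm{rk}(E)\alb_*[L]$, which is non-zero by assumption.

\medskip
\textbf{Step II}. \emph{Some cohomology sheaf of $\cN$ is not $\hbar$-torsion at some point $t\in\TT_1$.}

Otherwise, by compactness, a single power of $\hbar$ kills all cohomology sheaves on a neighbourhood of $\TT_1$. By Lemma \ref{lem-torsion}, the class of $\gr\cN$ is zero there. This contradicts Step I.

\medskip
\textbf{Step III}. \emph{Choice of $\xi$.}

Let $B=\CC[[z_1,\dots,z_k,\hbar]]$ be the completed local ring of $\oh_\TT[[\hbar]]$ at $t$, and let $N$ be the completed stalk of $\cN$. By Step II, the support of the perfect complex $N$ is not contained in $\{\hbar=0\}$. So it contains an integral curve on which $\hbar\neq0$. Normalizing this curve, we obtain a local homomorphism
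\[B\to\CC[[s]],\qquad\hbar\mapsto s^e,\quad z_j\mapsto\xi_j(s),\]
such that the cohomology of $N\otimes^L_B\CC[[s]]$ is not torsion. The series $\xi_j$ define a point $\xi\in\TT(\CC[[s]])$.

After the base change $\hbar=s^e$, take the Koszul complex of the central elements $z_j-\xi_j(s)$. This gives
\[N\otimes^L_B\CC[[s]]\cong\widehat\cP_x\circ\cV_\xi.\]
The right-hand side is also the tensor product of the stalk $(\widehat\cP\circ\cV_\xi)_x$ with the Koszul complex of $x_1,\dots,x_{2n}$. Hence the cohomology of this stalk is not $s$-torsion.
\end{proof}

We can now prove our first main theorem.

\begin{theorem}\label{thm-transfer}
Let $\cP$ be a balanced kernel on $Y\times X$, and let $f\colon L\to Y$ be a Lagrangian immersion such that $f^*w_Y\cdot w_2(L)$ is realizable.
\begin{enumerate}
\item The manifold $X$ contains a Lagrangian subvariety.
\item If $L$ has maximal Albanese dimension, then every point of $X$ lies on a Lagrangian subvariety. In particular, $X$ admits a Lagrangian covering family.
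\end{enumerate}
\end{theorem}

\begin{proof}
(1): The twisted sheaf $\cV/\hbar\cV$ is non-zero. After tensoring with a twisted vector bundle, it has a non-zero Hilbert polynomial, so its class in the Grothendieck group is non-zero. As $\cP$ induces an equivalence, the class of $\gr(\widehat\cP\circ\cV)$ is non-zero as well. By Lemma \ref{lem-torsion} and the compactness of $X$, some cohomology stalk of $\widehat\cP\circ\cV$ is not $\hbar$-torsion. We conclude by Proposition \ref{prop-purity}.

(2): This follows from Proposition \ref{prop-move}, Proposition \ref{prop-purity} and Lemma \ref{lem-special}(1).
\end{proof}

\section{Locally complete families of $K3^{[n]}$-type}\label{sec-degree}

In this section, we combine Theorem \ref{thm-transfer} with Theorem \ref{thm-markman} for explicit reflections.

\subsection{Multiplying and dividing the degree by a square}

Let $e_1,f_1$ and $e_2,f_2$ be standard bases of two orthogonal hyperbolic planes in $\Lambda_{K3}$. The components of the moduli spaces of polarized manifolds correspond to the monodromy orbits of primitive positive vectors in $\Lambda$. The monodromy group consists of the orientation-preserving isometries which act by $\pm1$ on $\Lambda^\vee/\Lambda$ (cf.~\cite{MarTor}).

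By Eichler's criterion (cf.~\cite{GHS}), the orbit of a primitive vector $h$ of divisibility $g$ is determined by $h^2$ and $\pm[h/g]\in\Lambda^\vee/\Lambda$. In particular,
\begin{itemize}
\item $h$ and $-h$ lie in the same orbit,
\item in a given degree, there is at most one orbit of divisibility one and at most one of divisibility two, and
\item every orbit contains a vector of the form $h=g(e_1+af_1)+a'\delta$.
\end{itemize}

\begin{theorem}\label{thm-degree}
Let $\cM$ be a component of the moduli space of polarized manifolds of $K3^{[n]}$-type of degree $2d$, and let $\cM'$ be the moduli space of degree $2dm^2$ and divisibility one. Then both assertions of Theorem \ref{intro-degree} hold.
\end{theorem}

\begin{proof}
Let $h=g(e_1+af_1)+a'\delta$ represent $\cM$. We set
\[r:=2mg,\qquad u:=e_2+rf_2-2f_1,\qquad h':=mh+u.\]
Both $u$ and $h'$ have pairing $1$ with $f_2$, so they have divisibility one. We have $u^2=2r\geq4$ and $(u,mh)=-r$. Hence
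\[\rho_u(mh)=h',\qquad h'^2=2dm^2,\qquad(u,h')=r.\]
Thus $h'$ represents $\cM'$, and $\rho_u$ exchanges the periods orthogonal to $h$ with those orthogonal to $h'$. By the surjectivity of the period map, it matches very general members of $\cM$ with very general members of $\cM'$. Theorem \ref{thm-markman} applies to each such pair, in either order. By Lemma \ref{lem-special}, it suffices to prove the conclusions for very general members.

If $Y$ has Picard number one, its primitive second cohomology is an irreducible rational Hodge structure. It is therefore killed by $f^*$ for any Lagrangian immersion $f\colon L\to Y$.

(1): Take $Y\in\cM$ and $X\in\cM'$. We have $f^*H^2(Y,\QQ)=\QQ f^*h$. So by assumption,
\[f^*(ju/r+\delta/2)+c_1(L)/2\in\alb^*H^2(\Alb(L),\QQ).\]
Then $f^*w_Y\cdot w_2(L)$ is realizable by Lemma \ref{lem-heisenberg}. Since the ample class $f^*h$ is pulled back from $\Alb(L)$, the Albanese map contracts no curve, so it is finite. Now Theorem \ref{thm-transfer}(2) applies.

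(2): Take $Y\in\cM'$ and $X\in\cM$. The class $u/r-f_2$ is orthogonal to $h'$, hence killed by $f^*$. So $f^*(u/r)\in H^2(L,\QQ)$ is the image of an integral class. Therefore,
\[f^*w_Y\cdot w_2(L)=\exp\bigl(\pi i\,(f^*\delta+c_1(L))\bigr)=1,\]
and Theorem \ref{thm-transfer} applies.
\end{proof}

\begin{remark}\label{rmk-limit}
A realizable class is trivial on the image of $\pi_2(L)$ in $H_2(L,\ZZ)$. In particular, the hypothesis of Theorem \ref{intro-degree}(1) fails if $L$ contains a rational curve. Moreover, rational isometries preserve the degree modulo squares. So our method needs at least one initial example in each square class.
\end{remark}

\subsection{Double EPW cubes}

A general polarized manifold of $K3^{[3]}$-type of degree $4$ and divisibility $2$ is a double EPW cube \cite{IKKR}. We now verify the hypothesis of Theorem \ref{intro-degree}(1) for this family.

\begin{proposition}\label{prop-cube}
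A very general double EPW cube $(Y,h)$ admits a Lagrangian immersion $f\colon L\to Y$ such that $c_1(L)=-2f^*h$ in $H^2(L,\QQ)$, and this class is pulled back from $\Alb(L)$.
\end{proposition}

\begin{proof}
Let $T$ be a very general GM threefold. The numerical Grothendieck group of its Kuznetsov component $\mathcal Ku(T)$ has a basis $\lambda_1,\lambda_2$ in which the Euler form is minus the identity matrix. The moduli space of stable objects of class $\lambda_1-\lambda_2$, for a Serre-invariant stability condition, is smooth of dimension $3$. Let $L$ be its component birational to the Hilbert scheme of twisted cubics on $T$ (cf.~\cite[Appendix B]{FGLZ}).

\medskip
\textbf{Step I}. \emph{The immersion $f$ and the canonical class.}

Let $W$ be the special GM fourfold branched along $T$. By \cite{PPZ}, $\mathcal Ku(W)$ is the Calabi--Yau double cover of $\mathcal Ku(T)$. It follows from the results there that the induced functor maps $L$ \'etale onto a component of the fixed locus of an anti-symplectic involution on a six-dimensional moduli space $Y$ of objects in $\mathcal Ku(W)$. This gives a Lagrangian immersion $f\colon L\to Y$.

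The manifold $Y$ has a polarization $h$ of degree $4$ and divisibility $2$. The periods of special GM fourfolds dominate the period space (cf.~\cite{DK}), so $Y$ is a very general double EPW cube. The involution acts by $-1$ on $h^\perp$, so it is the covering involution.

Its fixed locus is a smooth Lagrangian degeneracy locus of corank $3$ in $\mathrm{Gr}(3,6)$, and $h$ restricts to the Pl\"ucker class \cite{IKKR}. Its canonical class is $2h$ (cf.~\cite{Riz}). Indeed, its normal bundle in the Grassmannian is $\mathrm{Sym}^2\mathcal K^\vee$, where the kernel bundle $\mathcal K$ has rank $3$ and satisfies $2c_1(\mathcal K^\vee)=4h$. So adjunction gives $-6h+8h=2h$. Hence $c_1(L)=-2f^*h$.

\medskip
\textbf{Step II}. \emph{The class $c_1(L)$ is pulled back from $\Alb(L)$.}

Let $\cE$ be a twisted universal object on $L\times T$, with a rational Chern character defined by a choice of B-field, and let $p\colon L\times T\to L$ be the projection. The objects $E$ parameterized by $L$ have $\chi(E,E)=-2$ and $\dim\Ext^1(E,E)=3$, so $\Ext^2(E,E)=0$. Hence
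\[c_1(L)=-c_1\bigl(Rp_*R\cH om(\cE,\cE)\bigr).\]
Write $\ch(\cE)=v+a+b+\cdots$, ordered by the degree on $L$, with
\[v\in H^{\mathrm{ev}}(T),\qquad a\in H^1(L)\otimes H^3(T),\qquad b\in H^2(L)\otimes H^{\mathrm{ev}}(T).\]
The relative $R\mathrm{Hom}$ from each of the two exceptional bundles defining $\mathcal Ku(T)$ to $\cE$ vanishes. So $b$ lies in $H^2(L)\otimes\langle\ch(\lambda_1),\ch(\lambda_2)\rangle$. By Grothendieck--Riemann--Roch,
\[c_1\bigl(Rp_*R\cH om(\cE,\cE)\bigr)=\chi(v,b)-\chi(b,v)+p_*(a^2).\]
The first two terms cancel because the Euler form of $\mathcal Ku(T)$ is symmetric. The last term is a sum of products of classes in $H^1(L,\QQ)$, and these come from $\Alb(L)$.
\end{proof}

\begin{theorem}\label{thm-sixfold}
Let $X$ be a hyperk\"ahler manifold of $K3^{[3]}$-type with a line bundle whose degree is a non-zero perfect square. Then $X$ admits a Lagrangian covering family.
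\end{theorem}

\begin{proof}
The manifold $X$ is projective by Huybrechts' criterion. As $\Lambda$ is even, $X$ has a primitive divisor class $h'$ of degree $4m^2$ for some $m\geq1$. By Lemma \ref{lem-special}, we may replace $(X,h')$ by a very general deformation, provided we show that every point lies on a Lagrangian subvariety.

The divisibility of $h'$ divides $4$. It is not $4$, since this would give $h'^2\equiv-4\pmod{32}$. If it is $1$, we apply Proposition \ref{prop-cube} and the proof of Theorem \ref{thm-degree}(1).

If the divisibility is $2$, then $h'^2\equiv4\pmod8$, so $m$ is odd. Represent the polarization of double EPW cubes by $h=2(e_1+f_1)+\delta$, and set $u:=e_2+2mf_2-2f_1$. Then $u$ has divisibility one, $u^2=4m$ and $(u,h)=-4$. Hence
\[\rho_u(mh)=mh+2u.\]
This vector is primitive of degree $4m^2$ and divisibility $2$, so it lies in the orbit of $h'$. The proof of Theorem \ref{thm-degree}(1) now applies with this $u$.
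\end{proof}

\end{document}
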